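# Harmonic Measures of Denjoy Domains up to Bi-Lipschitz Equivalence

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and Statement of Main Results

Let $E$ be a compact subset of the real line $\mathbf R$, so that $\overline{\mathbf C}\setminus E$ is a Denjoy domain. The components of $\mathbf R\setminus E$, including the two unbounded ones, are called *gaps*. We write $g_E$ for the Green function of the domain and $\omega_E$ for its harmonic measure, both with pole at $\infty$. Put
$$B(x,r):=[x-r,x+r],\qquad \delta(y):=\operatorname{dist}(y,E).$$

We normalize $E$ so that its convex hull is $[-1,1]$. We assume that $E$ is *uniformly perfect*: for some $c>0$ it meets $\{y: cr\le|y-x|\le r\}$ whenever $x\in E$ and $0<r\le2$. By a theorem of Pommerenke [15], this is equivalent to $\operatorname{cap}(E\cap B(x,r))\ge c'r$, the scale-invariant form of regularity for the Dirichlet problem. Such a set may have zero or positive length.

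A basic problem is to decide what the metric properties of $E$ imply about $g_E$ and $\omega_E$. Its best understood instance comes from the work of Ancona [2] and Benedicks [6], who showed that one or two minimal Martin points lie over each boundary point of a Denjoy domain. Andrievskii separated the two cases geometrically.

**Theorem A** ([5, Theorem 1 and Remark 5]). *Let $F\subset\mathbf R$ be a regular compact set and let $x\in F$. There are two minimal Martin points over $x$ if and only if $g_F(z)=O(|z-x|)$ as $z\to x$. This happens if and only if the part of $\mathbf R\setminus F$ near $x$ can be covered by nonoverlapping intervals $I_j$ with endpoints in $F$ such that*
$$\inf_j\frac{\operatorname{cap}(F\cap I_j)}{\operatorname{cap}(I_j)}>0,\qquad \sum_j\Big(\frac{|I_j|}{\operatorname{dist}(x,I_j)}\Big)^2<\infty .$$

Related criteria and estimates are due to Carleson and Totik [9], Totik [17], and Carroll and Gardiner [10]. For thick sets, Jones and Marshall [13] proved that Carleson's homogeneity condition $|E\cap B(x,r)|\ge cr$ implies the absolute continuity of $\omega_E$. It also implies the *Widom condition* $\sum_G\max_G g_E<\infty$, where the sum is over the bounded gaps.

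For thin sets, recent work concerns *$s$-regular* sets. These are the supports of $s$-regular measures, that is, of measures with $\mu(B(x,r))\asymp r^s$ for $x$ in the support and $0<r\le2$.

**Theorem B** (Tolsa [16]). *If $E\subset\mathbf R$ is $s$-regular and $1/2\le s<1$, then $\dim\omega_E<s$.*

**Theorem C** (David, Jeznach and Julia [11] for $s<0.249$; Cai, Jeznach and Tolsa [7]). *For every $0<s<1/2$ there is an $s$-regular set $E\subset\mathbf R$ with $\dim\omega_E=s$.*

See [8] for planar sets that do not lie on a line.

Each of these results either exhibits a restriction that geometry imposes on harmonic measure, or shows that a suspected restriction is absent. All the restrictions involved are invariant under bi-Lipschitz changes of the variable. In this paper we find the complete list of such restrictions.

Call a probability measure $\mu$ with support $E$ *realizable* if there is an increasing bi-Lipschitz homeomorphism $f$ of $\mathbf R$ with
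$$f_*\mu=\omega_{f(E)} .$$
For $x\in E$ and $0<r<R\le2$, consider the one-sided Marcinkiewicz integrals and their complements,
$$J^\pm=J^\pm(x,r,R):=\int_r^R\frac{\delta(x\pm s)}{s^2}\,ds,\qquad I^\pm:=\log\frac Rr-J^\pm\ge0 .$$
Let $J:=J^++J^-$ and
$$\Theta_\kappa:=\log\frac{\mu(B(x,r))}{r^\kappa}-\log\frac{\mu(B(x,R))}{R^\kappa}.$$

**Theorem 1.** *Let $E$ be uniformly perfect and let $\mu$ be a probability measure with support $E$. Then (i) and (ii) are equivalent.*

*(i) $\mu$ is realizable.*

*(ii) There is $A\ge1$ such that for all $x\in E$, all $0<r<R\le2$ and both choices of sign,*
$$A^{-1}J-A\le\Theta_1\le AJ+A,\tag{1.1}$$
$$A^{-1}J^\pm-AI^\mp-A\le\Theta_{1/2}\le AJ^\pm-A^{-1}I^\mp+A.\tag{1.2}$$

*In this case $g_{f(E)}(f(x)+ir)\asymp\mu(B(x,r))$ for $x\in E$ and $0<r\le2$.*

The inequalities compare $E$ with three models: the line, where the exponent is $1$, and the two half-lines issuing from $x$, where it is $1/2$. The $J$-terms measure how much of the model is missing from $E$. The $I$-terms measure how much of $E$ lies outside the model.

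The criterion simplifies when $E$ is *porous*, that is, when every interval contains a subinterval of proportional length disjoint from $E$.

**Theorem 2.** *Let $E$ be uniformly perfect and porous, and let $\mu$ be a probability measure with support $E$. Then (i) and (ii) are equivalent.*

*(i) $\mu$ is realizable.*

*(ii) There are $c,\varepsilon>0$ such that for all $x\in E$ and $0<r<R\le2$,*
$$\mu(B(x,r))\ge c\,(r/R)^{1-\varepsilon}\mu(B(x,R)),\tag{1.3}$$
*and, whenever $x$ is an endpoint of a gap of length at least $R$,*
$$\mu(B(x,r))\ge c\,(r/R)^{1/2-\varepsilon}\mu(B(x,R)).\tag{1.4}$$

**Remark 1.** Take $\mu=\omega_E$ and let $r\to0$ in (1.1). We find that $g_E(x+ir)=O(r)$ if and only if $J(x,0,1)<\infty$, which is the form Theorem A takes for uniformly perfect sets. Thus (i)$\Rightarrow$(ii) in Theorem 1 continues the estimates of [5], [9] and [17]. The main point is the converse: there are no other bi-Lipschitz invariant restrictions. We make no claim about sets that are not uniformly perfect.

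**Remark 2.** An $s$-regular set with $0<s<1$ is uniformly perfect and porous. By Theorem 2, an $s$-regular probability measure on it is realizable if and only if $s<1/2$. This contains Theorem C and shows that no special set is needed there. For $s<1/2$, *every* $s$-regular probability measure on the line becomes exactly the harmonic measure of its support after a bi-Lipschitz change of the variable.

**Remark 3.** On the middle-third Cantor set, let $\mu$ be the measure under which each digit repeats the preceding one with probability $p$. Then $\mu$ is realizable if and only if $1/\sqrt3<p<2/3$.

**Remark 4.** There are three uniformly perfect sets, mapped onto one another by bi-Lipschitz homeomorphisms of $\mathbf R$, with the following properties. The first satisfies the Widom condition. The second does not, but its harmonic measure is absolutely continuous. The harmonic measure of the third has a nonzero singular part. Hence neither the Widom condition nor absolute continuity admits a bi-Lipschitz invariant criterion like that of Theorem A.

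To construct $f$ we use the comb domains of Akhiezer and Levin [1]. The measure $\mu$ determines the bases of the slits, and their heights are free. We choose all heights at once by a fixed point argument, so that an overstretched gap receives a tall slit and an overcompressed gap receives a short one. The idea of correcting harmonic measure by adjusting gaps appears in [11], where it is carried out one generation at a time for a particular Cantor set.

Section 2 contains estimates of Green functions and the facts we need about combs. Section 3 deals with sums over gaps. In Section 4 we study the sets obtained by varying the heights of the slits. Theorems 1 and 2 are proved in Sections 5 and 6, and Remarks 3 and 4 in Section 7.

## 2. Green Functions and Comb Domains

In this section $F$ is any regular compact set with convex hull $[-1,1]$. We write $g=g_F$, $\omega=\omega_F$ and $\delta=\operatorname{dist}(\cdot,F)$. Until (2.10), the positive constants $c,C$ and those implicit in $\asymp$ are absolute.

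Put $\gamma(x,r):=g(x+ir)$. Since $g(z)=\int\log|z-s|\,d\omega(s)-\log\operatorname{cap}F$, this function increases strictly with $r$, and $\omega(B(x,r))\le C\gamma(x,r)$. By the Poisson formula,
$$\frac{\gamma(x,r)}r=\frac1\pi\int\frac{g(s)\,ds}{(s-x)^2+r^2},\tag{2.1}$$
so $\gamma(x,r)/r$ decreases.

Fix $x\in F$ and write $\gamma(r)=\gamma(x,r)$. The two monotonicity properties and Harnack's inequality give, for $s\in B(x,r)$ and $0\le y\le r$,
$$c\,\frac yr\,\gamma(r)\le g(s+iy)\le C\gamma(r),\qquad \omega(B(x,r))\le C\gamma(r).\tag{2.2}$$
Harnack's inequality in the disk of radius $\delta(s)$ about $s$ then gives
$$g(s)\ge c\,\delta(s)\gamma(r)/r\qquad(s\in B(x,r)).\tag{2.3}$$

For a bounded gap $G$ let $v_G:=\max_Gg$. Let $y_G$ be the endpoint of $G$ farther from $x$, and let $r_G:=|y_G-x|$. Using (2.2) and (2.3) at $x$ and at $y_G$, we get
$$c\,\frac{|G|}{r_G}\le\frac{v_G}{\gamma(r_G)}\le C,\qquad v_G\asymp\gamma(y_G,|G|),\qquad\int_Gg\asymp v_G|G|.\tag{2.4}$$
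Below, $[x,y]$ denotes the segment joining $x$ and $y$, in either order.

**Lemma 1.** *For $y\in F\setminus\{x\}$,*
$$\gamma(|y-x|)\asymp\omega([x,y])+\max_{[x,y]}g.\tag{2.5}$$

*Proof.* Let $r=|y-x|$. The lower bound for $\gamma(r)$ is in (2.2). For the upper bound, choose a smooth $\zeta$ supported in $[x,y]$ with $0\le\zeta\le1$, $\int\zeta\ge r/2$ and $|\zeta''|\le Cr^{-2}$. Put $k(\eta)=\int g(s+i\eta)\zeta(s)\,ds$.

Then $k'(0+)=\pi\int\zeta\,d\omega$ and $k''(\eta)=-\int g(s+i\eta)\zeta''(s)\,ds$. By (2.2) and Taylor's formula, for $0<\eta\le r$,
$$c\eta\gamma(r)\le k(\eta)\le r\max_{[x,y]}g+\pi\eta\,\omega([x,y])+C\eta^2\gamma(r)/r.$$
Take $\eta$ to be a small multiple of $r$. $\Box$

For $0<r<R$ let $\Theta^*_\kappa:=\log(\gamma(r)/r^\kappa)-\log(\gamma(R)/R^\kappa)$, and let
$$P^\pm:=\int_r^R\frac{g(x\pm s)}{\gamma(s)}\frac{ds}s,\qquad Q^\pm:=\int_{r<\pm(y-x)\le R}\frac{d\omega(y)}{\gamma(|y-x|)}.$$
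By (2.2), both are at most $C(1+\log(R/r))$.

**Lemma 2.** *We have*
$$c(P^++P^-)-C\le\Theta_1^*\le C(P^++P^-)+C,\tag{2.6}$$
$$cP^\pm-CQ^\mp-C\le\Theta^*_{1/2}\le CP^\pm-cQ^\mp+C,\tag{2.7}$$
$$\log\frac{\gamma(R)}{\gamma(r)}\le C\int_r^R\frac{\omega(B(x,s))}{\gamma(s)}\frac{ds}s+C.\tag{2.8}$$
*If the interval $x\pm(r,R)$ lies in a bounded gap $G$, then*
$$P^\pm\le C\Big(\frac{v_G}{\gamma(r_G)}\Big)^2\Big(1+\log\frac Rr\Big).\tag{2.9}$$

*Proof.* Translate $x$ to $0$. Let either $h(z)=|\operatorname{Im}z|$ and $\kappa=1$, or $h(z)=|\operatorname{Im}\sqrt z|$ and $\kappa=1/2$. In the first case $h=0$ on $\mathbf R$, and $\Delta h$ is the measure $2\,ds$ on $\mathbf R$. In the second case $h(s)=0$ and $h(-s)=\sqrt s$ for $s>0$, and $\Delta h$ is the measure $s^{-1/2}ds$ on $(0,\infty)$.

By (2.2),
$$k(\rho):=\int_0^{2\pi}g(\rho e^{i\theta})h(e^{i\theta})\,d\theta\asymp\gamma(\rho).$$
Green's identity gives Carleman's formula
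$$\rho^{2\kappa+1}\big(\rho^{-\kappa}k(\rho)\big)'=2\pi\int_{|z|<\rho}h\,d\omega-\int_{|z|<\rho}g\,\Delta h .$$
It holds for mollifications of $g$, and passes to the limit in integrated form.

Divide by $\rho^{\kappa+1}k(\rho)$ and integrate over $(r,R)$. The left side gives $-\Theta_\kappa^*+O(1)$. On the right side, a point at distance $s<R$ from $0$ receives the weight
$$\int_{\max(s,r)}^R\frac{d\rho}{\rho^{\kappa+1}k(\rho)}.$$
For $r\le s\le R/2$ this is comparable to $s^{-\kappa}/\gamma(s)$. For all $s$ it is at most $C\max(s,r)^{-\kappa}/\gamma(\max(s,r))$. By (2.2), the points with $s<r$ or $s>R/2$ therefore contribute $O(1)$. This proves (2.6) and (2.7), the second choice of sign following by reflection.

Estimate (2.8) follows in the same way from Jensen's formula $\rho k'(\rho)=2\pi\omega(B(0,\rho))$, which corresponds to $h=1$.

To prove (2.9), suppose first that $|G|\le r_G/2$. Then $P^\pm\le Cv_G|G|/(r_G\gamma(r_G))$, and we apply (2.4). If $|G|>r_G/2$, then $v_G\ge c\gamma(r_G)$ by (2.4), and the general bound for $P^\pm$ suffices. $\Box$

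If $F$ is uniformly perfect, then
$$\gamma(r)\le C(r/R)^\alpha\gamma(R),\qquad \omega(B(x,r))\asymp\gamma(r)\qquad(0<r\le R\le2).\tag{2.10}$$
Here $\alpha\in(0,1]$ and the constants depend only on the constant of uniform perfectness. The first estimate is the standard Hölder decay under the capacity density condition (see [3], [15]), combined with (2.2). For the second, choose $\varepsilon$ so that the mean of $g$ on $|z-x|=\varepsilon r$ is at most half of its mean on $|z-x|=r$. By Jensen's formula, the difference of the two means is at most $\omega(B(x,r))\log(1/\varepsilon)$.

We now recall the comb representation ([1], [4], [5, Section 2], [12]). Let $u_j\in(0,1)$ be distinct and let $v_j>0$, with $v_j\to0$ if there are infinitely many. Let $\psi$ map the upper half-plane conformally onto
$$\{w:\ 0<\operatorname{Re}w<\pi,\ \operatorname{Im}w>0\}\setminus\bigcup_j(\pi u_j,\pi u_j+iv_j],$$
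sending $-1,1,\infty$ to $0,\pi,\infty$. The map $\psi$ is continuous up to $\mathbf R$. The set $F=\psi^{-1}([0,\pi])$ is regular, $g_F=\operatorname{Im}\psi$, and $\operatorname{Re}\psi(y)=\pi\omega_F([-1,y])$ for $y\in[-1,1]$. Thus the bounded gaps of $F$ correspond to the slits. The $j$-th gap has harmonic measure $u_j$ to its left, and the maximum of $g_F$ on it is $v_j$.

The function $e^{i(\pi-\psi)}$ extends by reflection to the Riemann map, normalized at $\infty$, of $\overline{\mathbf C}\setminus[-1,1]$ onto the exterior of a disk with radial slits. Suppose that the $u_j$ are fixed and that the heights converge, uniformly in $j$, to positive limits. By Carathéodory's kernel theorem, the Green functions converge locally uniformly off $[-1,1]$. Hence the harmonic measures converge weakly.

## 3. Sums over Gaps

Let $E$ be uniformly perfect and let $\mu$ be a probability measure with support $E$. For $x\in E$ write $M(r)=M_x(r):=\mu(B(x,r))$. In this section we assume that
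$$c\,r/R\le M(r)/M(R)\le C(r/R)^\alpha\qquad(x\in E,\ 0<r<R\le2)\tag{3.1}$$
for some $\alpha>0$. The left inequality says in particular that $\mu$ is doubling. It implies the right one, because a doubling measure on a uniformly perfect set gives a definite part of the mass of $B(x,r)$ to $B(x,r)\setminus B(x,cr)$. So (3.1) holds under (1.1). By (2.10), it also holds for $\mu=\omega_E$. Constants may now depend on $E$ and $\mu$.

For a gap $G$, let $u_G$ be the mass of $\mu$ to its left. Put $m_G:=\mu(3G)$ if $G$ is bounded, where $3G$ is the concentric interval of triple length. Put $m_G:=1$ if $G$ is unbounded. We record four elementary facts.

First, for distinct gaps $G$ and $H$,
$$|u_G-u_H|\ge c\min(m_G,m_H).\tag{3.2}$$
This is clear if both are unbounded. Otherwise let $|G|\le|H|$, and let $y$ be the endpoint of $G$ facing $H$. There is a point of $E$ at distance between $c|G|$ and $|G|/2$ from $y$, and it must lie between $G$ and $H$. Hence $E\cap B(y,c|G|)$ lies between $G$ and $H$, and doubling gives (3.2). In particular, only finitely many $m_G$ exceed a given positive number.

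Second, for $x,y\in E$,
$$M(|y-x|)\asymp\mu([x,y])+\max_{G\subset[x,y]}m_G.\tag{3.3}$$
Indeed, the middle third of $[x,y]$ either meets $E$ or lies in a gap, and doubling applies in both cases.

Third, let $n^\pm$ be the number of dyadic $\rho\in[r,R]$ for which $E$ meets $x\pm[\rho,2\rho]$. Then
$$I^\pm+1\asymp n^\pm+1\asymp1+\int_{r<\pm(y-x)\le R}\frac{d\mu(y)}{M(|y-x|)}.\tag{3.4}$$
The second relation follows from doubling. For the first, write $I^\pm=\int_r^R(s-\delta(x\pm s))s^{-2}ds$. If $x\pm s_0\in E$, the interval $(s_0,2s_0)$ contributes at least $1/2$ to such an integral. A single gap contributes at most $2$, by direct computation.

Fourth, we have a packing estimate. Let points $u_j$ lie in an interval of length $X$. Let $0<p_j\le p$, and suppose that $|u_j-u_k|\ge c\min(p_j,p_k)$ for $j\ne k$. Counting the $p_j$ in each dyadic range gives
$$\sum_jp_j^2\le Cp(X+p).\tag{3.5}$$

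**Lemma 3.** *Let $0<\alpha\le1$ and let $b\ge0$ be integrable on $\mathbf R$. Consider a family of intervals $B(y,\sigma)$ of bounded radii, each of which satisfies*
$$\int\frac{\min(b(s),\tau)^\alpha}{\tau^{1+\alpha}}\,ds\ge c_0,\qquad\text{where }\ \tau=\sigma+|s-y|.$$
*Then there are members $B_i=B(y_i,\sigma_i)$ of the family such that every member lies in some $5B_i$, and $\sum_i\sigma_i^2\le C(\alpha,c_0)\int b$.*

*Proof.* Choose disjoint $B_i$ by Vitali's covering lemma. Put $\tau_i=\sigma_i+|s-y_i|$ and $b_i=\min(b,\tau_i)$. For any $\varepsilon>0$,
$$b_i^\alpha\le(\varepsilon\sigma_i)^\alpha+b_i^{1+\alpha}/(\varepsilon\sigma_i).$$
The first term contributes $2\varepsilon^\alpha/\alpha$ to the integral, and we make this at most $c_0/2$. Since $|s-\xi|\le\tau_i$ for $\xi\in B_i$, it follows that
$$\sigma_i^2\le C\sigma_i\int\Big(\frac{b_i}{\tau_i}\Big)^{1+\alpha}ds\le C\int\!\!\int_{B_i}\min\Big(1,\frac{b(s)}{|s-\xi|}\Big)^{1+\alpha}d\xi\,ds .$$
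Now sum over $i$. The inner integral, taken over all of $\mathbf R$, equals $(2+2/\alpha)b(s)$. $\Box$

The next lemma is a local relative of the estimates between $\sum v_G^2$ and $\int g$ that are familiar for comb mappings (compare [14] and [5, Lemma 3]). The "side $\pm$" means the right or the left side of $x$.

**Lemma 4.** *Let $F$, $x$, $r$, $R$ be as in Section 2, and define $u_G$ by means of $\omega_F$. Let $\mathcal G$ be a family of bounded gaps on the side $\pm$ with $r<r_G\le R$. Suppose that for some $K\ge1$,*
$$|u_G-u_H|\ge c_0K^{-1}\min(v_G,v_H)\qquad(G,H\in\mathcal G,\ G\ne H).$$
*Then, with $C$ depending only on $c_0$,*
$$\sum_{G\in\mathcal G}\Big(\frac{v_G}{\gamma(r_G)}\Big)^2\le CK(P^\pm+1).\tag{3.6}$$
*If $F$ is uniformly perfect and $R\le2$, then, with constants depending on $F$,*
$$P^\pm+1\asymp J^\pm+1.\tag{3.7}$$

*Proof.* Fix $\rho=2^kr<R$ with $k\ge0$. Put $t=\gamma(\rho)$ and $X=x\pm[\rho/2,5\rho/2]$. Let $\Sigma$ be the sum of $(v_G/t)^2$ over the gaps in $\mathcal G$ with $\rho<r_G\le2\rho$. For (3.6) it suffices to show that $\Sigma\le CK(\rho t)^{-1}\int_Xg$.

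At most five of these gaps have $|G|>\rho/4$, and each contributes $O(1)$. If there is such a gap, then $\int_X\delta\ge c\rho^2$, and $\int_Xg\ge c\rho t$ by (2.3). So we need only consider gaps with $|G|\le\rho/4$.

For such a gap write $\Phi(\sigma)=\gamma(y_G,\sigma)/\sigma$, so that $\Phi(\rho/2)\asymp t/\rho$. If $\Phi(|G|)\le3\Phi(\rho/2)$, then $v_G\le C|G|t/\rho$. In this case (2.4) bounds $(v_G/t)^2$ both by $C(\rho t)^{-1}\int_Gg$ and by $C\rho^{-2}\int_G\delta$.

For each remaining gap choose $\sigma\in(|G|,\rho/2)$ with $\Phi(\sigma)=3\Phi(\rho/2)$. In formula (2.1) for $\Phi(\sigma)$, the points outside $B(y_G,\rho/2)$ contribute at most $2\Phi(\rho/2)$. Hence, with $\tau=\sigma+|s-y_G|$,
$$\int_{B(y_G,\rho/2)}\frac{g(s)}{\tau^2}\,ds\ge c\,\frac t\rho,\qquad g(s)\le C\gamma(y_G,\tau)\le C\tau\,\frac t\rho .$$
Thus Lemma 3 applies to the intervals $B(y_G,\sigma)$, with $\alpha=1$ and $b=(\rho/t)g\mathbf 1_X$.

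By (2.2), both $\omega(5B_i)$ and the heights $v_G$ of the gaps in $5B_i$ are at most $C\sigma_it/\rho$. Applying (3.5) to the numbers $v_G/K$, we see that the gaps of $\mathcal G$ in $5B_i$ contribute at most $CK\sigma_i^2/\rho^2$ to $\Sigma$. Summation over $i$ proves (3.6).

Now let $F$ be uniformly perfect. Then $v_G\asymp\omega(3G)$ by (2.4) and (2.10). By (3.2), we may take for $\mathcal G$ all bounded gaps in the given range, with $K=1$. Moreover, (2.10) improves the pointwise bound above to $g(s)\le C(\delta(s)/\tau)^\alpha\tau t/\rho$. Hence Lemma 3 applies with this $\alpha$ and with $b=\delta\mathbf 1_X$. We obtain $\Sigma\le C\rho^{-2}\int_X\delta$, and therefore
$$\sum_{G\in\mathcal G}(v_G/\gamma(r_G))^2\le C(J^\pm+1).$$
The logarithmic length of the part of $(r,R)$ occupied by a gap exceeds the contribution of that gap to $J^\pm$ by at most $2$. At most one gap meeting $x\pm(r,R)$ is not in $\mathcal G$. Summing (2.9) over the gaps thus gives $P^\pm\le C(J^\pm+1)$. The opposite inequality follows from (2.3). $\Box$

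It is convenient to index scales by mass. For $0<t\le1$, let $\ell(t)$ be the largest $r\le2$ with $M(r)=t$. For an interval $U\subset(0,1]$ with endpoints $0<t_1<t_2$, put
$$L(U):=\log\frac{t_2}{t_1},\qquad N(U):=\log\frac{\ell(t_2)}{\ell(t_1)}.$$
Let $J^\pm(U)$ and $I^\pm(U)$ correspond to the radii $\ell(t_1)$ and $\ell(t_2)$. For these radii $\Theta_\kappa=\kappa N-L$.

Let $d_G$ be the mass between $x$ and the gap $G$. For a bounded gap put
$$t_G:=M(r_G),\qquad w_G:=(m_G/t_G)^2,\qquad J_G:=J(y_G,|G|,r_G).$$
Let $S^\pm(U)$ be the sum of $w_G$ over the bounded gaps on the side $\pm$ with $t_G\in U$, and let $S=S^++S^-$. By (3.1), (3.2) and (3.5),
$$L-C\le N\le C(L+1),\qquad S\le C(L+1).\tag{3.8}$$
Given $D\ge0$, call a bounded gap *deep* if $J_G\ge D$. This notion depends on $x$.

**Lemma 5.** *Suppose that $\mu$ satisfies (1.1). Then $S^\pm(U)\le C(J^\pm(U)+1)$. Moreover, the deep gaps contribute at most $Ce^{-cD}(S^\pm(U)+1)$ to $S^\pm(U)$.*

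*Proof.* Put $q_G=(|G|/r_G)^2$, so that $q_G\le Cw_G$ by (3.1). For sums over the gaps on the side $\pm$ with $r<r_G\le R$, we have $\sum q_G\le4J^\pm+1$. Hence both assertions follow from the estimate
$$\sum_{J_G\ge D}w_G\le Ce^{-cD}\Big(1+\sum q_G\Big)\qquad(D\ge0).\tag{3.9}$$

Take $\rho$ and $X$ as in the proof of Lemma 4, and consider the gaps with $\rho<r_G\le2\rho$. If $|G|>\rho/4$ or $J(y_G,|G|,\rho/2)\le1$, then $J_G\le C$, and $w_G\le Cq_G$ by (1.1). So these gaps satisfy (3.9).

For each other gap choose $\sigma\in(|G|,\rho/2)$ with $J(y_G,\sigma,\rho/2)=1$. Apply Lemma 3 to the intervals $B(y_G,\sigma)$, with $\alpha=1$ and $b=\delta\mathbf 1_X$. By (1.1) and doubling, $\mu(5B_i)\le C\sigma_iM(\rho)/\rho$.

Let $G$ be deep and $B(y_G,\sigma)\subset5B_i$. Then $D\le J_G\le2\log(\sigma/|G|)+C$, so (3.1) gives $m_G\le Ce^{-cD}\mu(5B_i)$. By (3.5), the sum of $m_G^2$ over such gaps is at most $Ce^{-cD}\mu(5B_i)^2$. Summing over $i$, we bound the total weight of these deep gaps by
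$$Ce^{-cD}\rho^{-2}\int_X\delta\le Ce^{-cD}\sum_{H\cap X\ne\emptyset}\min(1,|H|^2/\rho^2).$$

We need this only for those $\rho$ for which $X$ contains some $y_G$. Then every gap $H$ meeting $X$ has an endpoint in $X$, so it is counted for boundedly many $\rho$. If $H$ is bounded, its term is at most $Cq_H$. The values of $\rho$ comparable to $r$ or $R$, and the gap containing $x\pm R$, contribute $O(e^{-cD})$. This proves (3.9). $\Box$

## 4. Preliminary Constructions

Throughout this section $\mu$ satisfies (1.1) and (1.2). Let $0<\lambda<1<K$. The constants $c,C$ depend only on $E$ and $\mu$. The constants $C_K$ may also depend on $K$, and the constants $C_*$ on both $K$ and $\lambda$. None of them depends on $D$.

Choose any number $\lambda_G\in[\lambda,K]$ for each bounded gap $G$ of $E$. Let $E'$ be the set whose comb has the data
$$u_G\quad\text{and}\quad v_G:=\lambda_Gm_G .$$
The distribution functions of $\mu$ and $\omega_{E'}$ are continuous, and their intervals of constancy occur at the same levels. Hence there is a unique increasing homeomorphism $f$ of $\mathbf R$ which is the identity outside $[-1,1]$, maps each gap $G$ affinely onto a gap $G'$ of $E'$, and satisfies
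$$f_*\mu=\omega_{E'}.$$
Our aim is to choose the $\lambda_G$ so that $f$ is bi-Lipschitz.

Fix $x\in E$. From now on $\gamma(r)=g_{E'}(f(x)+ir)$. Let $\ell'$ be the inverse function of $\gamma$. Comparison with the Green function of $[-1,1]$ gives $\gamma(r)\ge\operatorname{arcsinh}r$, so $\ell'(1)\le2$.

Put $N'(U)=\log(\ell'(t_2)/\ell'(t_1))$. Let $P^\pm(U)$ and $Q^\pm(U)$ be the quantities of Section 2 for the set $E'$, the point $f(x)$ and the radii $\ell'(t_1),\ell'(t_2)$. For these radii $\Theta_\kappa^*=\kappa N'-L$. Finally, let
$$t'_G:=\gamma(|f(y_G)-f(x)|),\qquad a(x,t):=\log\frac{\ell'(t)}{\ell(t)} .$$
Note that $a(x,t_1)-a(x,t_2)=N(U)-N'(U)$.

**Lemma 6.** *The set $E'$ is uniformly perfect, with a constant independent of $\lambda$ and of the $\lambda_G$. Moreover,*
$$L\le N'\le C_K(L+1),\qquad |a(x,1)|\le C_K.\tag{4.1}$$
*For $y\in E\setminus\{x\}$ and $t=M(|y-x|)$,*
$$c\lambda t\le\gamma(|f(y)-f(x)|)\le CKt,\tag{4.2}$$
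$$\Big|\log\frac{|f(y)-f(x)|}{|y-x|}-a(x,t)\Big|\le C_*.\tag{4.3}$$

*Proof.* Suppose that $E'$ misses $\{y:\varepsilon r\le|y-f(x)|\le r\}$, where $r\le2$ and $\varepsilon<1/4$. The points $f(x)\pm r/2$ lie in two gaps $G'$ and $H'$, which are not both unbounded. By Jensen's formula, the mean of $g_{E'}$ on $|z-f(x)|=r/2$ is at least $|u_G-u_H|\log\frac1{2\varepsilon}$. Harnack's inequality and (3.2) give
$$c\,|u_G-u_H|\log\frac1{2\varepsilon}\le K\min(m_G,m_H)\le CK|u_G-u_H| .$$
So $\varepsilon\ge e^{-CK}$, and $E'$ is uniformly perfect.

Inequalities (4.2) follow from (2.5) and (3.3). Also $\gamma(2)\le CK$ by (2.5). Now (4.1) and (4.3) follow from (3.1), from (2.10) for $E'$, and from the monotonicity of $\gamma(r)/r$. $\Box$

The next lemma shows that the stretching of a gap that is not deep is determined by the function $a(x,\cdot)$.

**Lemma 7.** *For every bounded gap $G$,*
$$\Big|\log\frac{|G'|}{|G|}-a(x,t_G)\Big|\le C_*(1+J_G).\tag{4.4}$$

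*Proof.* We first show that $P^\pm(U)\le C_*(J^\pm(U)+1)$. For a gap $H$, let $T_H$ and $T'_H$ be the intervals filled by $M(|y-x|)$ and by $\gamma(|f(y)-f(x)|)$ as $y$ runs over $\overline H$. Let $j_H$ be the contribution of $H$ to $J^\pm(U)$. By (4.2) and (3.1),
$$L(U\cap T'_H)\le L(U\cap T_H)+C_*\le j_H+C_* .$$
By (2.9), (4.1) and (4.2), a bounded gap $H$ contributes at most
$$C_*w_H(1+j_H)\le C_*(w_H+j_H)$$
to $P^\pm(U)$. An unbounded gap contributes at most $C_*(1+j_H)$. All but at most one of the contributing gaps have $t'_H\in\overline U$, and then $t_H$ is within a factor $C_*$ of $U$. The claim follows from (3.8) and Lemma 5.

By (2.6) and (1.1), we now have $|N'(U)-N(U)|\le C_*(J(U)+1)$, for every base point in $E$. Apply this at the point $y=y_G$, between the radii $|G|$ and $r_G$:
$$|a(y,M_y(|G|))-a(y,M_y(r_G))|\le C_*(1+J_G).$$
By (4.3), $a(y,M_y(|G|))$ is within $C_*$ of $\log(|G'|/|G|)$. By (4.3) at $y$ and at $x$, $a(y,M_y(r_G))$ is within $C_*$ of $a(x,t_G)$. $\Box$

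The two remaining lemmas are the core of the proof. Tall slits make $E'$ shrink at least as fast as $E$ when the mass decreases, and short slits do the opposite.

**Lemma 8.** *There are $K$ and $D_0$ such that the following holds for all $\lambda\in(0,1)$ and $D\ge D_0$. If $\lambda_G=K$ for every bounded gap with $t_G\in U$ that is not deep, then*
$$N'(U)\ge N(U)-C_* .$$

*Proof.* We use a large constant $\Lambda$. Then $K$ is taken large in terms of $\Lambda$, and $D_0$ large in terms of $K$. The constants $c,C$ do not depend on $\Lambda$. By (3.8), it suffices to prove the inequality for $U_0=(K^2t_1,\lambda K^{-2}t_2)$, which we may assume to be nonempty.

Call a gap *large* if $d_G\le K^{2/3}m_G$. Taking unions over the large gaps on the side $\pm$, put
$$\mathcal A^\pm=\bigcup[d_G,K^{2/3}m_G],\qquad Z^\pm=\bigcup[d_G,K^{11/12}m_G].$$
These unions are locally finite in $(0,\infty)$. A component of $Z^\pm$ with endpoints $p<q$ satisfies $q\ge K^{1/4}p$. We call $[p,\Lambda p]$ its *foot* and $(K^{-1/4}q,q]$ its *head*. The heads of $Z^\pm$ do not meet $\mathcal A^\pm$.

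*Step 1.* Let $V\subset U_0\cap Z^\pm$ be an interval that meets no foot. Write
$$\mu^\pm(t)=\mu(x\pm[0,\ell(t)]),\qquad \omega^\pm(t)=\omega_{E'}(f(x)\pm[0,\ell'(t)]).$$
We claim that
$$\omega^\pm(t)\le\mu^\pm(Ct/\Lambda)\le Ct/\Lambda\quad(t\in V),\qquad Q^\pm(V)\le C\Lambda^{-1}I^\pm(V)+C.\tag{4.5}$$

Let $t\in V$. Then $t/\Lambda\in Z^\pm$, so some large gap $G$ on this side satisfies
$$d_G\le t/\Lambda\le K^{11/12}m_G.$$
These properties persist if we replace $G$ by a gap of maximal mass $m$ among $G$ and the gaps between $x$ and $G$. After this replacement, (3.2) shows that every gap $H$ between $x$ and $G$ has $m_H\le Cd_G$. By (3.3), $M(\operatorname{dist}(x,G))\le Cd_G$. Hence $d_G\le\mu^\pm(Ct/\Lambda)$.

To obtain $\omega^\pm(t)\le d_G$, we show that $G'$ is not contained in $B(f(x),\ell'(t))$. This is clear if $G$ is unbounded. If $G$ is bounded, then by (2.2) it suffices to show that $v_G/t$ is large. By (3.3),
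$$cm_G\le t_G\le CK^{2/3}m_G .$$
It follows that $t_G>t_1$. It also follows, by (3.1), that $J_G\le2\log(r_G/|G|)\le C_K$, so $G$ is not deep. If $t_G<t_2$, then $v_G=Km_G\ge K^{1/12}t/\Lambda$. If $t_G\ge t_2$, then $v_G\ge c\lambda K^{-2/3}t_2\ge cK^{4/3}t$. This proves the first part of (4.5).

For the second part put $\varepsilon=C/\Lambda<1$. Integration by parts and the bound $\mu^\pm(t)\le t$ give
$$Q^\pm(V)\le C+\int_V\frac{\mu^\pm(\varepsilon t)}{t^2}\,dt\le C+\varepsilon\log\frac1\varepsilon+\varepsilon\int_V\frac{\mu^\pm(t)}{t^2}\,dt .$$
The last integral is at most $C(I^\pm(V)+1)$, by another integration by parts and (3.4).

*Step 2.* Let $V\subset U_0$ be an open interval disjoint from $\mathcal A^\pm$. We claim that
$$J^\pm(V)\le CK^{-2/3}L(V)+C,\qquad J^\pm(V)\le CK^{-1/3}P^\pm(V)+C.\tag{4.6}$$

Let $G$ be a gap on the side $\pm$ such that $T_G$ contains some $t\in V$. Let $H$ be $G$ or a gap between $x$ and $G$. Then $d_H\le t$, and therefore $m_H<K^{-2/3}t$. In particular, $G$ is bounded, and $|G|/r_G\le Cm_G/t_G\le1/2$. So $G$ contributes at most $Cw_G$ to $J^\pm(V)$. Together with (3.5), this gives
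$$J^\pm(V)\le C(S^\pm(V)+1),\qquad S^\pm(V)\le CK^{-2/3}(L(V)+1).\tag{4.7}$$
The first part of (4.6) follows.

For the same gaps, (3.3) gives $d_G\ge ct_G$. Hence, by (2.5),
$$ct_G\le t'_G\le CK^{1/3}t_G .$$
If $t_G\in V$ but $t'_G\notin V$, then $t_G$ is within logarithmic distance $C\log K$ of an endpoint of $V$. By (4.7) for subintervals of $V$, such gaps have total weight at most $CK^{-2/3}\log K\le C$. By Lemma 5, the deep gaps have total weight at most $(S^\pm(V)+1)/2$.

Let $\mathcal G$ consist of the remaining gaps on this side with $t_G\in V$. For them $v_G=Km_G$, so (3.2) allows us to apply (3.6) to $E'$:
$$cK^{4/3}\sum_{\mathcal G}w_G\le\sum_{\mathcal G}(v_G/t'_G)^2\le CK(P^\pm(V)+1).$$
Since $S^\pm(V)\le2\sum_{\mathcal G}w_G+C$, the second part of (4.6) follows.

*Step 3.* Let $n$ be the total number of components of $Z^+$ and $Z^-$ that meet $U_0$. Cut $U_0$ at the endpoints of these components, of their heads and of their feet. This gives at most $4n+1$ open intervals. Those lying in feet contribute at least $-Cn\log\Lambda$ to $N'-N$, by (3.8). For any other interval $V$ we claim that
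$$N'(V)-N(V)\ge-C,\qquad\text{and}\qquad N'(V)-N(V)\ge\tfrac12L(V)-C\ \text{ if $V$ lies in a head.}$$
There are three cases.

(a) $V$ meets neither $Z^+$ nor $Z^-$. Then $N'\ge L+c(P^++P^-)-C$ by (2.6), and $N\le L+AJ+A$ by (1.1). The claim follows from (4.6).

(b) $V$ lies in exactly one of the two sets, say $Z^-$. By (2.7), (4.5) and (1.2),
$$N'\ge2L+cP^+-C\Lambda^{-1}I^--C,\qquad N\le2L+2AJ^+-2A^{-1}I^-+2A .$$
With (4.6) for the side $+$, this gives $N'\ge N-C$.

Suppose in addition that $V$ lies in a head. Since $I^-\le N\le C(L+1)$, we have $N'\ge\frac74L+cP^+-C$. Now (4.6) applies to the side $-$ as well, so (1.1) gives $N\le\frac54L+AJ^++C$. Hence $N'-N\ge\frac12L-C$.

(c) $V\subset Z^+\cap Z^-$. Then $L\le C\Lambda^{-1}N'+C$ by (2.8) and (4.5). By (3.8), $N+L\le N'+C$.

This proves the claim. At least $n-4$ heads lie entirely in $U_0$. Each has logarithmic length $\frac14\log K$, and no point belongs to more than two heads. Therefore
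$$N'(U_0)-N(U_0)\ge\frac{n-4}{16}\log K-C(n+1)\log\Lambda\ge-C_K .\qquad\Box$$

**Lemma 9.** *For every $K>1$ there are $\lambda\in(0,1)$ and $D_1$ such that the following holds for $D\ge D_1$. If $\lambda_G=\lambda$ for every bounded gap with $t_G\in U$ that is not deep, then*
$$N'(U)\le N(U)+C_* .$$

*Proof.* By (4.1) we may assume that $U\subset(0,\sqrt\lambda\,]$. By (2.2) there is $c_1\in(0,1)$ such that $t\ge c_1d_G$ for all $t\in T'_G$. For any gap $G$ put
$$W_G=[c_1d_G,\sqrt\lambda\,m_G],\qquad \widehat W_G=[c_1d_G,c_2m_G].$$
These intervals may be empty. We fix $c_2$ so small that, by (3.2), the $\widehat W_G$ are pairwise disjoint. We take $\sqrt\lambda<c_2$.

Let $G_1,\dots,G_n$ be the gaps for which $W_G$ meets $U$. For all of them except the one whose interval lies highest, $\widehat W_G\setminus W_G\subset U$. Hence
$$\sum_kL(U\cap\widehat W_{G_k})-\sum_kL(U\cap W_{G_k})\ge(n-1)\log\frac{c_2}{\sqrt\lambda}.\tag{4.8}$$

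We first estimate $N$ from below. On any interval, (1.1) and Lemma 5 give $N\ge L+cS-C$. Now let $V=U\cap\widehat W_G$, where $G=G_k$ lies on the side $\mp$. Since $d_G\le(c_2/c_1)m_G$ and $c_2$ is small, (3.2) gives $m_H\le Cd_G$ for the gaps $H$ between $x$ and $G$. By (3.3), the interval $T_G$ begins below $Cd_G$ and ends above $cm_G$. So it contains $V$, up to pieces of bounded logarithmic length. Consequently $I^\mp(V)\le C$ and $S^\mp(V)\le C$. By (1.2) and Lemma 5, $N\ge2L+cS-C$ on $V$.

Adding these estimates over at most $2n+1$ intervals, we get
$$N(U)\ge L(U)+\sum_kL(U\cap\widehat W_{G_k})+cS(U)-C(n+1).\tag{4.9}$$

Next we estimate $N'$ from above. Let $Y^\pm$ be the set obtained from $U$ by removing the $W_G$ with $G$ on the side $\pm$. On $U\cap W_G$, where $G$ is on the side $\mp$, we use the bound $N'\le2L+CP^\pm+C$ from (2.7). This interval lies in $Y^\pm$, because the $W_G$ are disjoint. On the remaining intervals we use (2.6). Thus
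$$N'(U)\le L(U)+\sum_kL(U\cap W_{G_k})+C\big(P^+(Y^+)+P^-(Y^-)\big)+C(n+1).\tag{4.10}$$

Suppose that a gap $G$ contributes to $P^\pm(Y^\pm)$, and let $t\in T'_G\cap Y^\pm$. If $H$ is $G$ or a gap between $x$ and $G$, then $t\ge c_1d_H$ and $t\notin W_H$. Hence $t>\sqrt\lambda\,m_H$. In particular, $G$ is bounded. By (3.3) and (4.2),
$$t^*_G:=c\sqrt\lambda\,t_G\le t\le t'_G\le CKt_G .$$
By (2.9), and by (2.10) for $E'$, the contribution of $G$ is at most
$$C_K\Big(\frac{v_G}{t'_G}\Big)^2\Big(1+\log\frac{t'_G}{t^*_G}\Big)\le C_K\Big(\frac{v_G}{t_G^*}\Big)^2\le C_K\frac{\lambda_G^2}{\lambda}\,w_G .$$

If $t_G\in U$ and $G$ is not deep, the last expression is $C_K\lambda w_G$. The deep gaps with $t_G\in U$ are controlled by Lemma 5. If $t_G\notin U$, then $t_G$ is within a factor $C_*$ of an endpoint of $U$, and (3.8) applies. Therefore
$$P^+(Y^+)+P^-(Y^-)\le\big(C_K\lambda+C_*e^{-cD}\big)S(U)+C_* .$$

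Combining this with (4.8)–(4.10), we obtain
$$N'(U)-N(U)\le\Big(C-\log\frac{c_2}{\sqrt\lambda}\Big)n+\big(C_K\lambda+C_*e^{-cD}-c\big)S(U)+C_* .$$
Choose first $\lambda$ small and then $D_1$ large, so that both coefficients are negative. $\Box$

## 5. Proof of Theorem 1

*Proof of (i)$\Rightarrow$(ii).* First let $\mu=\omega_E$. By (2.10), $\Theta_\kappa=\Theta^*_\kappa+O(1)$. By (2.10) and (3.4), $Q^\pm+1\asymp I^\pm+1$. By (3.7), $P^\pm+1\asymp J^\pm+1$. So (2.6) and (2.7) give (1.1) and (1.2).

In general $f(E)$ is uniformly perfect, and an affine map makes its convex hull $[-1,1]$. It remains to transfer the inequalities from $(f(E),\omega_{f(E)})$ at $f(x)$ to $(E,\mu)$ at $x$. By doubling, $\Theta_\kappa$ changes by $O(1)$. The quantity $J^\pm+1$ changes by a bounded factor, as a change of variable in the integral shows. So does $I^\pm+1$, by the first relation in (3.4). Hence (1.1) and (1.2) hold with a larger $A$.

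The last assertion of the theorem follows from (2.10).

*Proof of (ii)$\Rightarrow$(i).* Fix $K$ by Lemma 8, then $\lambda$ by Lemma 9, and put $D=\max(D_0,D_1)$. Let $\Pi$ be the set of all families $(\lambda_G)$ with $\lambda_G\in[\lambda,K]$. With the product topology, it is compact, convex and metrizable.

Each length $|G'|$ is a continuous function on $\Pi$. Indeed, since only finitely many $m_G$ exceed a given positive number, convergence in $\Pi$ implies uniform convergence of the heights $v_G$. By Section 2, the measures $\omega_{E'}$ then converge weakly. If $x\in E$ is not an endpoint of a gap, then $f(x)$ is the only point $y$ with $\omega_{E'}([-1,y])=\mu([-1,x])$. So $f(x)$ converges to the value given by the limiting family. Such points $x$ are dense in $E$. By (4.2) and the bound $\gamma(r)\ge\operatorname{arcsinh}r$, the maps $f$ are equicontinuous on $E$. Hence they converge at the endpoints of the gaps as well.

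By the Schauder–Tychonoff theorem, there is a family in $\Pi$ such that, for every bounded gap,
$$\lambda_G=\min\Big\{K,\ \max\Big\{\lambda,\ \frac{|G'|}{|G|}\Big\}\Big\}.\tag{5.1}$$
We show that the corresponding map $f$ is bi-Lipschitz.

By (4.1), (4.4) and (5.1), there is a number $a_0$, independent of $x$, with the following properties:

- $|a(x,1)|<a_0$;
- if $G$ is not deep and $a(x,t_G)>a_0$, then $\lambda_G=K$;
- if $G$ is not deep and $a(x,t_G)<-a_0$, then $\lambda_G=\lambda$.

Suppose that $a(x,t_1)>a_0$, and let
$$t_2=\inf\{t\in(t_1,1]:a(x,t)\le a_0\}.$$
By (3.8) and (4.1), $a(x,t_2)\le a_0+C_K$. If $t_2>t_1$, then $a(x,\cdot)>a_0$ on $U=(t_1,t_2)$, so Lemma 8 applies to $U$. It gives
$$a(x,t_1)=a(x,t_2)+N(U)-N'(U)\le a_0+C_* .$$
Thus $a\le a_0+C_*$ everywhere. The same argument with Lemma 9 gives $a\ge-a_0-C_*$.

By (4.3), $f$ is bi-Lipschitz on $E$. It is increasing, affine on the bounded gaps, and equal to the identity outside $[-1,1]$. Hence it is bi-Lipschitz on $\mathbf R$. By construction, $f_*\mu=\omega_{f(E)}$. $\Box$

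## 6. Proof of Theorem 2

Porosity gives
$$J^\pm\le\log(R/r)\le C(J^\pm+1).\tag{6.1}$$
We always have $\Theta_\kappa\le\kappa\log(R/r)$ and $I^\pm\le\log(R/r)$. So the right-hand inequalities in (1.1) and (1.2) hold for every $\mu$. By (6.1), the left-hand inequality in (1.1) is equivalent to (1.3).

*Proof of (i)$\Rightarrow$(ii).* It remains to prove (1.4). Let $x$ be an endpoint of a gap of length at least $R$ lying on the side $\mp$. Then $I^\mp\le2$, and (1.4) follows from (1.2) and (6.1).

*Proof of (ii)$\Rightarrow$(i).* It remains to prove the left-hand inequality in (1.2). By (3.4), the interval $(r,R)$ can be cut into at most $C(I^\mp+1)$ intervals $(p,q)$ such that either $q\le4p$ or $x\mp(p,q)$ lies in a gap.

In the first case, (1.3) gives $\Theta_{1/2}\ge-C$ for the radii $p,q$. In the second case the gap has length at least $q-p$, and it has an endpoint within distance $p$ of $x$. Using (1.4) at this endpoint, together with doubling, we get $\Theta_{1/2}\ge\varepsilon\log(q/p)-C$. Summation gives
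$$\Theta_{1/2}\ge\varepsilon\log(R/r)-C(I^\mp+1)\ge\varepsilon J^\pm-C(I^\mp+1)$$
for the radii $r,R$. Now apply Theorem 1. $\Box$

## 7. Other Proofs

*Proof of Remark 3.* Let $0<p<1$. The mass $\mu(B(x,3^{-k}))$ is comparable to the mass of the interval of generation $k$ that contains $x$. Over $j$ further generations this mass is multiplied by a factor of at least $c\min(p,1-p)^j$, and this order is attained. So (1.3) means that $\min(p,1-p)>1/3$.

At an endpoint of a gap, the digits below the scale of the gap are all equal, and the factor is comparable to $p^j$. So (1.4) means that $p>3^{-1/2}$. Now apply Theorem 2. $\Box$

*Proof of Remark 4.* Starting from $[-1,1]$, replace an interval by its two end subintervals of relative length $1/16$. Declare an interval *terminal*, and do not subdivide it, as soon as its address contains more left turns than right turns. The limit set $E$ is uniformly perfect. It consists of the terminal intervals and a set of length zero.

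For $1/4<p<3/4$, define $\mu_p$ by giving the fraction $p$ of the mass to the left subinterval at each division. On each terminal interval, distribute the mass according to the arcsine law. We check that $\mu_p$ satisfies (1.1) and (1.2).

Let $\rho$ be the length of the terminal interval containing $x$, and put $\rho=0$ if there is none. The quantities $\Theta_\kappa$, $J^\pm$ and $I^\pm$ are additive over adjacent ranges of radii. So it suffices to consider the cases $R\le\rho$ and $r\ge\rho$. Note that every interval of the construction is flanked by gaps at least $14$ times as long as itself.

If $R\le\rho$, the inequalities are those for a single interval and its harmonic measure. They hold by Theorem 1.

Let $r\ge\rho$. For $s>\rho$, any point of $E$ in $x\pm[s,2s]$ lies in an interval of the construction whose length is between $s/112$ and $s/7$. Hence (6.1) holds, and with it the right-hand inequalities in (1.1) and (1.2). Each division multiplies the length by $1/16$ and the mass by at least $\min(p,1-p)>16^{-1/2}$. So $\Theta_{1/2}\ge\varepsilon\log(R/r)-C$ for some $\varepsilon>0$, which gives both left-hand inequalities.

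By Theorem 1, there is a bi-Lipschitz map $f_p$ that carries $\mu_p$ to the harmonic measure of $E_p=f_p(E)$. Let $T$ be the first time at which a random walk started at $0$ reaches $1$, if its steps are $+1$ with probability $p$ and $-1$ otherwise. The singular part of $\omega_{E_p}$ has mass $\mathbf P(T=\infty)$. By (2.4) and (2.10), the Widom sum of $E_p$ is comparable to $\sum_G\mu_p(3G)$. This is comparable to the sum of the masses of all subdivided intervals, which equals $\mathbf ET$.

For $p=3/5$ we have $\mathbf ET<\infty$. For $p=1/2$, the time $T$ is almost surely finite but $\mathbf ET=\infty$. For $p=2/5$ we have $\mathbf P(T=\infty)=1/3$. Thus $E_{3/5}$, $E_{1/2}$ and $E_{2/5}$ are the required sets. $\Box$

## References

[1] N. I. Akhiezer and B. Ya. Levin, *Generalization of S. N. Bernstein's inequality for derivatives of entire functions* (Russian), in: Studies in Modern Problems of the Theory of Functions of a Complex Variable, Moscow, 1960.

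[2] A. Ancona, *Une propriété de la compactification de Martin d'un domaine euclidien*, Ann. Inst. Fourier 29 (1979).

[3] A. Ancona, *On strong barriers and an inequality of Hardy for domains in $\mathbf R^n$*, J. London Math. Soc. 34 (1986).

[4] V. V. Andrievskii, *The highest smoothness of the Green function implies the highest density of a set*, Ark. Mat. 42 (2004).

[5] V. V. Andrievskii, *Positive harmonic functions on Denjoy domains in the complex plane*, arXiv preprint (2006); J. Anal. Math. 104 (2008).

[6] M. Benedicks, *Positive harmonic functions vanishing on the boundary of certain domains in $\mathbf R^n$*, Ark. Mat. 18 (1980).

[7] Y. Cai, C. Jeznach and X. Tolsa, *Failure of dimension drop for harmonic measure on Ahlfors regular flat boundaries*, arXiv:2610.15805.

[8] Y. Cai, C. Jeznach and X. Tolsa, *A circular Cantor construction without dimension drop for harmonic measure*, arXiv:2610.15759.

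[9] L. Carleson and V. Totik, *Hölder continuity of Green's functions*, Acta Sci. Math. (Szeged) 70 (2004).

[10] T. Carroll and S. J. Gardiner, *Lipschitz continuity of the Green function in Denjoy domains*, Ark. Mat. 46 (2008).

[11] G. David, C. Jeznach and A. Julia, *Cantor sets with absolutely continuous harmonic measure*, J. Éc. polytech. Math. 10 (2023).

[12] A. Eremenko and P. Yuditskii, *Comb functions*, Contemp. Math. 578 (2012).

[13] P. W. Jones and D. E. Marshall, *Critical points of Green's function, harmonic measure, and the corona problem*, Ark. Mat. 23 (1985).

[14] P. Kargaev and E. Korotyaev, *Effective masses and conformal mappings*, Comm. Math. Phys. 169 (1995).

[15] Ch. Pommerenke, *Uniformly perfect sets and the Poincaré metric*, Arch. Math. 32 (1979).

[16] X. Tolsa, *The dimension of harmonic measure on some AD-regular flat sets of fractional dimension*, arXiv:2301.04084.

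[17] V. Totik, *Metric properties of harmonic measures*, Mem. Amer. Math. Soc. 184 (2006), no. 867.
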